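\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}

\title{Half-integral routing and multicuts in directed graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of routing as many as possible of a given set of terminal pairs in a directed graph. If the paths must be disjoint, then a fractional routing of arbitrarily large value need not yield even two paths. We show that if each vertex may be used twice, then a fractional routing of value $F$ can be rounded in polynomial time to a routing of $\Omega(F^{1/192})$ pairs, regardless of the size of the graph. It follows that directed multicut has the half-integral Erd\H{o}s--P\'osa property with a polynomial bound: either $k$ pairs can be routed half-integrally, or $k^{O(1)}$ vertices separate all the pairs. We also obtain an approximation algorithm for routing with congestion two whose ratio is sublinear in the number of pairs. With congestion one, achieving such a ratio is NP-hard.
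\end{abstract}

\section{Introduction}

A \emph{routing instance} is a pair $(G,\cD)$, where $G$ is a finite directed graph and $\cD$ is a set of ordered pairs of vertices. All paths and walks are directed. A \emph{demand path} is a path from $s$ to $t$ for some $(s,t)\in\cD$. A \emph{routing of $k$ pairs with congestion $c$} consists of demand paths for $k$ distinct pairs such that each vertex lies on at most $c$ of them. It is \emph{integral} if $c=1$ and \emph{half-integral} if $c=2$. A \emph{fractional routing} assigns nonnegative weights to the demand paths so that the paths through any vertex have total weight at most one. Its \emph{value} is the sum of the weights. A \emph{multicut} is a set of vertices meeting every demand path.

Let $F$ be the maximum value of a fractional routing. Every multicut has at least $F$ vertices. Cheriyan, Karloff and Rabani \cite{CKR} proved a converse: there is always a multicut of size $O(F^3)$. Gupta \cite{Gupta} improved the bound to $O(F^2)$. Thus multicuts are controlled by fractional routings, independently of the size of $G$ and of $\cD$. They are not controlled by integral routings, since a planar grid can have large $F$ and no two disjoint demand paths \cite{GVY}.

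This leaves the question of whether the fractional paths can be replaced by paths of bounded congestion. To our knowledge, it was not known for any fixed $c$ whether the number of pairs routable with congestion $c$ must tend to infinity with $F$. The main result of this article answers the question with the smallest possible congestion and a polynomial bound.

\begin{theorem}\label{thm:round}
There is an absolute constant $C$ with the following property. For all $k\ge1$, every routing instance with a fractional routing of value at least $Ck^{192}$ has a half-integral routing of $k$ pairs. Moreover, such a routing can be found in time polynomial in the size of the instance.
\end{theorem}

We make no attempt to optimize the exponent, but some polynomial loss is unavoidable; see Section~\ref{sec:lower}. Together with Gupta's bound, Theorem~\ref{thm:round} gives an approximate min-max relation.

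\begin{theorem}\label{thm:EP}
For all $k\ge1$, every routing instance has either a half-integral routing of $k$ pairs or a multicut of size $O(k^{384})$.
\end{theorem}

Theorem~\ref{thm:round} also has an algorithmic consequence. Guruswami et al.\ \cite{GKRSY} showed that, for edge-disjoint paths, it is NP-hard to distinguish instances in which all pairs can be routed from those in which only one can. The situation changes at congestion two.

\begin{corollary}\label{cor:approx}
The maximum number of pairs in a half-integral routing can be approximated in polynomial time within a factor $O(|\cD|^{191/192})$. The same holds when congestion is measured on edges instead of vertices.
\end{corollary}

Earlier rounding results for general directed graphs depend on $n=|V(G)|$. Randomized rounding \cite{RT,Srinivasan} routes $F/n^{O(1/c)}$ pairs with congestion $c$, and Chuzhoy, Guruswami, Khanna and Talwar \cite{CGKT} showed that a loss of $n^{\Omega(1/c)}$ is necessary. These bounds say nothing when $F$ is small compared with $n$. Bounds independent of $n$ are known for undirected graphs, where Chuzhoy and Li \cite{CL} attain edge congestion two with a loss polylogarithmic in $|\cD|$. Chekuri, Ene and Pilipczuk \cite{CEP} attain constant congestion for symmetric demands in planar directed graphs.

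On the structural side, Kawarabayashi, Kr\'al', Kr\v{c}\'al and Kreutzer \cite{KKKK} proved a half-integral Erd\H{o}s--P\'osa theorem for directed cycles through prescribed vertices. Edwards, Muzi and Wollan \cite{EMW} showed that any $k$ pairs can be routed half-integrally in a sufficiently highly connected directed graph. Giannopoulou et al.\ \cite{GKKK} gave an algorithm which, for a fixed number of pairs, routes all of them half-integrally or certifies that they cannot all be routed integrally. The last two results route through brambles of depth two, for which Campos, Lopes, Nogueira and Sau \cite{CLNS} recently obtained a polynomial bound. In our setting no such bramble need exist, since $G$ may be acyclic.

The proof of Theorem~\ref{thm:round} has two steps. We first choose the fractional routing to consist of shortest paths, and sample $k$ of them. If this fails, then some path is crossed by the others in many places. From these crossings we build a layered subgraph, called a \emph{strip}, in which a path can move from anywhere in one layer to anywhere in a slightly later one. Strips are a weak relative of the systems of well-linked sets in \cite{CC,HKMM}. The main difficulty is to keep distant layers disjoint when $G$ has cycles. We do this by showing that the round-trip distance \cite{CW} to a suitable vertex is almost monotone along all the relevant paths.

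In the second step we join the sources to the strip by one family of disjoint paths, join the strip to the sinks by another, and correct the pairing inside the strip. This is the scheme that Edwards, Muzi and Wollan \cite{EMW} use with a bramble. In a strip, the paths to the sinks may be forced back through every layer, so that the correcting paths would create congestion three. We show that whenever this cannot be avoided, the two families intersect so often that they contain a half-integral routing by themselves.

Section~\ref{sec:frac} treats fractional routings. We find the strip in Section~\ref{sec:find} and link in it in Section~\ref{sec:link}. The three results above are deduced in Section~\ref{sec:proofs}, and Section~\ref{sec:lower} recalls the examples which limit them.

\section{Fractional routings}\label{sec:frac}

A \emph{linkage} is a set of pairwise vertex-disjoint paths. A set $X$ is \emph{linked to} $Y$ if there is a linkage of $|X|$ paths from $X$ to $Y$. We use Menger's theorem in the following form.

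\begin{theorem}[Menger; Perfect \cite{Perfect}]\label{thm:menger}
Let $Y$ be a set of vertices in a directed graph. The sets linked to $Y$ are the independent sets of a matroid. The rank of a set $X$ in this matroid is the minimum size of a vertex set meeting all paths from $X$ to $Y$.
\end{theorem}

Applying this to the closure of an independent set gives the next statement.

\begin{corollary}\label{cor:closure}
Let $X$ be linked to $Y$, and let $\overline X$ consist of $X$ and all vertices $x$ such that $X\cup\{x\}$ is not linked to $Y$. Then some set of $|X|$ vertices meets all paths from $\overline X$ to $Y$.
\end{corollary}

A probability distribution $\mu$ on demand paths is \emph{$\varepsilon$-spread} if each vertex lies on a $\mu$-random path with probability at most $\varepsilon$. It is \emph{geodesic} if the edges of $G$ can be given positive lengths so that every path in the support of $\mu$ is a shortest path between its ends.

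\begin{lemma}\label{lem:geo}
If there is a fractional routing of value at least $1/\varepsilon$, then there is an $\varepsilon$-spread geodesic distribution.
\end{lemma}

\begin{proof}
Normalizing the fractional routing gives an $\varepsilon$-spread distribution. Among all $\varepsilon$-spread distributions, let $\mu$ minimize the expected number of vertices of a path. This is a linear program. Let $y_v\ge0$ be the optimal dual variable for the constraint at $v$. By complementary slackness, each path $Q$ in the support of $\mu$ minimizes $\sum_{v\in V(Q)}(1+y_v)$ over all demand paths. Give each edge $(u,v)$ the length $1+y_v$.
\end{proof}

A path \emph{visits $X,Y,Z$ in order} if it contains a vertex of $X$, a later vertex of $Y$, and a still later vertex of $Z$. The next lemma describes what happens when sampling fails.

\begin{lemma}\label{lem:hub}
Let $k,D\ge2$ be integers, and put
\[
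\delta=\frac1{4k^3D^2},\qquad M=8k^3D^4,\qquad \beta=\frac{\delta}{4M^3}.
\]
Let $\mu$ be an $\varepsilon$-spread distribution with $\varepsilon\le\delta$. Then either there is a half-integral routing of $k$ pairs, or there are paths $P,Q_0$ in the support of $\mu$, disjoint subpaths $J_1,\dots,J_D$ of $P$, and vertices $q_i\in V(J_i)$ such that:
\begin{enumerate}
\item $q_1,\dots,q_D$ occur on $Q_0$ in this order;
\item $J_1,\dots,J_D$ occur on $P$ in this order or in the reverse order;
\item for all $a<b<c$, a $\mu$-random path visits $J_a,J_b,J_c$ in order with probability at least $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a subpath \emph{heavy} if a $\mu$-random path meets it with probability at least $\delta$. Traverse each path in the support, cutting off a piece as soon as it becomes heavy. Every piece, including a possible last piece which is not heavy, is met with probability at most $\delta+\varepsilon\le2\delta$.

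Suppose first that each path in the support has fewer than $M$ heavy pieces, and so at most $M$ pieces in all. If three paths have a common vertex, then the second and third meet the same piece of the first. For three independent random paths this has probability at most $4M\delta^2=2/k^3$. Two independent random paths have the same first vertex with probability at most $\varepsilon$. Now sample $k$ paths independently. The expected number of triples with a common vertex, plus pairs with the same first vertex, is at most
\[
\binom k3\frac2{k^3}+\binom k2\varepsilon<1.
\]
So some sample is a half-integral routing of $k$ pairs.

We may therefore assume that a path $P$ in the support has $M$ disjoint heavy subpaths $I_1,\dots,I_M$. A random path meets at least $\delta M=2D^2$ of them in expectation. Hence it meets at least $D^2$ of them with probability at least $\delta/2$. Call a triple $(I_a,I_b,I_c)$ \emph{rare} if a random path visits it in order with probability less than $\beta$. The probability of visiting some rare triple in order is at most $M^3\beta=\delta/4$. So there is a path $Q_0$ in the support which meets at least $D^2$ of the subpaths and visits no rare triple in order.

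Choose one vertex of $Q_0$ in each subpath that it meets. By the Erd\H{o}s--Szekeres theorem, some $D$ of these vertices, listed along $Q_0$, occur on $P$ in the same order or in the reverse order. Take them as $q_1,\dots,q_D$, and let $J_i$ be the subpath containing $q_i$.
\end{proof}

\section{Finding a strip}\label{sec:find}

Given sets $L_0,\dots,L_h$, we write $L[i,j]=L_i\cup\dots\cup L_j$. A \emph{strip of width $N$ and length $h$} in $(G,\cD)$ consists of a subgraph $H$ of $G$, a partition of $V(H)$ into \emph{layers} $L_0,\dots,L_h$, pairs $(s_j,t_j)\in\cD$ for $1\le j\le N$, and three linkages $\cA=\{A_j\}$, $\cA'=\{A'_j\}$ and $\cB=\{B_j\}$ of $N$ paths each, satisfying the following.
\begin{itemize}
\item[\bf S1:] The ends of each edge of $H$ lie in the same layer or in consecutive layers.
\item[\bf S2:] If $1\le i$ and $i+2\le i'\le h-1$, then from every vertex of $L_i$ to every vertex of $L_{i'}$ there is a path of $H$ contained in $L[i-1,i'+1]$.
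\item[\bf S3:] Each $A_j$ and each $A'_j$ is a path of $H$ from $L_0$ to $L_h$, and $A_j$ starts at $s_j$.
\item[\bf S4:] Each $B_j$ is a path of $G$ from the last vertex of $A'_j$ to $t_j$.
\end{itemize}
Paths from different linkages may intersect, and the paths of $\cB$ may meet $H$ anywhere.

The \emph{reverse} of an instance is obtained by reversing every edge and every pair. It has a half-integral routing of $k$ pairs if and only if the original instance does. The goal of this section is the following.

\begin{theorem}\label{thm:strip}
There is an absolute constant $C_0$ such that the following holds for all integers $k,N,h\ge2$. If an instance has a fractional routing of value at least $C_0k^{12}(Nh)^{15}$, then it has a half-integral routing of $k$ pairs, or it or its reverse has a strip of width $N$ and length $h$.
\end{theorem}

We need one preparatory lemma. Let $\mu$ be geodesic, let $D\ge6$, and let $P,Q_0,J_i,q_i$ be as in the second outcome of Lemma~\ref{lem:hub}. This outcome is preserved if we reverse the instance and all the paths, keep the edge lengths, and replace each index $i$ by $D+1-i$.

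For $a\le b$, let $P[a,b]$ be the smallest subpath of $P$ containing $J_a$ and $J_b$. Given an index $\omega$, call a path \emph{anchored} if it is a single vertex, or if it is a subpath of a path in the support of $\mu$ which goes on to meet $J_\omega$ after the subpath ends.

\begin{lemma}\label{lem:separate}
Possibly after reversing the instance, there is an index $\omega\ge D/2$ with the following property. Let $2\le a$ and $a+12\le b<\omega$. Let $R'$ be an anchored path ending in $P[2,a]$. Let $R$ be either a single vertex of $P[b,\omega-1]$, or an anchored path from $J_c$ to $J_{c'}$ with $b\le c<c'<\omega$. Then $R$ and $R'$ are disjoint.
\end{lemma}

\begin{proof}
Let $d$ denote distance with respect to the edge lengths. Every subpath of a path in the support is a shortest path. In both cases below we first choose $\omega$, and then suppose that $R$ and $R'$ have a common vertex $v$. We write $x'$ for the last vertex of $R'$, and $y$ and $x$ for the first and last vertices of $R$.

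\medskip
{\bf Case 1:} $J_1,\dots,J_D$ occur on $P$ in this order.

Put $\omega=D$. There is a vertex $z$ of $J_\omega$ with $d(v,z)\ge d(x',z)$. Indeed, if $R'$ is a single vertex then any $z$ will do, and otherwise $v,x',z$ occur in this order on a shortest path for some $z$. The vertices $x',y,x,z$ occur in this order on $P$, and $x'\ne y$. Therefore
\[
d(v,z)\ \ge\ d(x',z)\ >\ d(y,z)\ =\ d(y,x)+d(x,z)\ \ge\ d(v,x)+d(x,z)\ \ge\ d(v,z),
\]
a contradiction.

\medskip
{\bf Case 2:} $J_1,\dots,J_D$ occur on $P$ in the reverse order.

Let $\rho(u,u')=d(u,u')+d(u',u)$ be the round-trip distance. It is symmetric and satisfies the triangle inequality, though it may be infinite. If $u_1,u_2,u_3$ occur in this order on a shortest path, then
\begin{equation}\label{eq:mono}
\rho(u_1,u_2)\le\rho(u_1,u_3)\qquad\text{and}\qquad\rho(u_2,u_3)\le\rho(u_1,u_3).
\end{equation}
This follows from $d(u_1,u_3)=d(u_1,u_2)+d(u_2,u_3)$ and the triangle inequality for $d$.

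Put $r_i=\rho(q_i,q_{i+1})$. The shortest paths $Q_0$ and $P$ pass through the vertices $q_i$ in opposite orders. Hence $0<r_i<\infty$, and $\rho(q_i,q_j)=r_i+\dots+r_{j-1}$ for $i<j$. Choose $\omega\in\{2,\dots,D-1\}$ to minimize $e=r_{\omega-1}+r_\omega$. By reversing the instance if necessary, we may assume that $\omega\ge D/2$. Define
\[
\psi(u)=\rho(q_{\omega+1},u).
\]
By \eqref{eq:mono}, $\psi$ is nondecreasing along $P$ from $q_{\omega+1}$ onwards. Since $J_\omega$ lies between $q_{\omega+1}$ and $q_{\omega-1}$ on $P$, every vertex $z$ of $J_\omega$ has $\psi(z)\le\psi(q_{\omega-1})=e$.

Now let $u$ precede $u'$ on an anchored path, and let $z$ be a later vertex of $J_\omega$ on the path of the support containing it. By \eqref{eq:mono},
\[
\psi(u')\le\rho(u',z)+e\le\rho(u,z)+e\le\psi(u)+2e.
\]
The resulting inequality is trivial if $u=u'$. Applying it to $R'$ and to $R$, we obtain
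\[
\psi(x')\le\psi(v)+2e\le\psi(y)+4e.
\]
On the other hand, $q_{\omega+1},y,q_{b-1},q_{a+1},x'$ occur in this order on $P$. So $\psi(y)$ is finite and
\[
\psi(x')-\psi(y)\ \ge\ \psi(q_{a+1})-\psi(q_{b-1})\ =\ r_{a+1}+\dots+r_{b-2}.
\]
This sum has at least ten terms, and any two consecutive terms add up to at least $e$. It is therefore at least $5e$, a contradiction since $e>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strip}]
Put $m=4N$, $g=3h+3$ and $D=4mg+6$. Define $\delta,M,\beta$ as in Lemma~\ref{lem:hub}, and put $\varepsilon=\beta/(gm)$. Then
\[
1/\varepsilon=2^{13}gm\,k^{12}D^{14}=O\bigl(k^{12}(Nh)^{15}\bigr).
\]
So for a suitable $C_0$, Lemma~\ref{lem:geo} gives an $\varepsilon$-spread geodesic distribution $\mu$. We may assume that the second outcome of Lemma~\ref{lem:hub} holds. Let $\omega\ge2mg+3$ be given by Lemma~\ref{lem:separate}, reversing the instance if that lemma requires it.

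Divide $J_2,\dots,J_{2mg+1}$ into $g$ consecutive \emph{groups} of $2m$ subpaths, and divide each group into $m$ consecutive pairs. Let $K_{w,r}$ be the smallest subpath of $P$ containing the $r$th pair of group $w$. The paths $K_{w,r}$ are pairwise disjoint. Of the two members of the pair, the one which comes first on $P$ is the \emph{entrance} of $K_{w,r}$, and the other is its \emph{exit}.

For $1\le r\le m$ we define the following sets of paths in the support of $\mu$.
\begin{itemize}
\item For $1\le w<g$, the set $\mathcal Q_{w,r}$ consists of the paths which visit the exit of $K_{w,r}$, the entrance of $K_{w+1,r}$, and $J_\omega$ in order.
\item The set $\mathcal Q_{0,r}$ consists of the paths which visit the entrance of $K_{1,r}$, the exit of $K_{g,r}$, and $J_\omega$ in order.
\end{itemize}
Each of these sets has probability at least $\beta$. For each member of each set, fix three vertices witnessing its membership. The \emph{link} of a member of $\mathcal Q_{w,r}$, where $w\ge1$, is its subpath between the first two of these vertices. The \emph{prefix} of a member of $\mathcal Q_{0,r}$ is its initial segment up to the first of them, and its \emph{suffix} is its final segment from the second. All links and prefixes are anchored.

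Let $X_0$ be the union of all prefixes. For $1\le w<g$, let $X_w$ be the union of the links of all members of $\mathcal Q_{w,1},\dots,\mathcal Q_{w,m}$ and the smallest subpath of $P$ containing groups $w$ and $w+1$. Put $H=X_0\cup\dots\cup X_{g-1}$.

\begin{claim}
If $w'\ge w+3$, then $X_w$ and $X_{w'}$ are disjoint.
\end{claim}

Let $a$ be the last index in group $w+1$, and let $b$ be the first index in group $w'$. Then $b-a\ge2m+1\ge12$. Every vertex of $X_w$ lies on a path which can serve as $R'$ in Lemma~\ref{lem:separate}, and every vertex of $X_{w'}$ lies on a path which can serve as $R$. This proves the claim.

For $v\in V(H)$, let $\iota(v)$ be the least $w$ with $v\in V(X_w)$. Define
\[
L_i=\{v:3i\le\iota(v)\le3i+2\}\qquad(0\le i\le h).
\]
By the claim, every vertex $v$ of $X_w$ satisfies $w-2\le\iota(v)\le w$. This gives S1.

To see S2, let $x\in L_i$ and $x'\in L_{i'}$, and put $w=\iota(x)$ and $w'=\iota(x')$. Then $w\ge3$ and $w+2\le w'\le g-4$. Following a link if necessary, we can go inside $X_w$ from $x$ to a vertex $p$ of the subpath of $P$ used to define $X_w$. In the same way, we can reach $x'$ inside $X_{w'}$ from a vertex $p'$ of the corresponding subpath for $X_{w'}$.

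If the groups occur on $P$ in increasing order, we follow $P$ from $p$ to $p'$. Otherwise, we follow $P$ from $p$ to the first vertex of a link from $\mathcal Q_{w-1,1}$. We then use links and the paths $K_{w,1},K_{w+1,1},\dots$ alternately until we reach the entrance of $K_{w'+2,1}$, and from there we follow $P$ to $p'$. In either case the walk lies in $X_{w-1}\cup\dots\cup X_{w'+1}$, and hence in $L[i-1,i'+1]$. This proves S2.

It remains to find the pairs and the linkages. Let $G^*$ be obtained from disjoint copies of $H$ and $G$ by adding an edge from each vertex of $L_h$ in the copy of $H$ to the same vertex in the copy of $G$. We define a random walk in $G^*$ as follows. Choose $r\in\{1,\dots,m\}$ uniformly. For $0\le w<g$, choose $Q_w'$ according to $\mu$ conditioned on $\mathcal Q_{w,r}$. Let $(s,t)\in\cD$ be the ends of $Q'_0$. In the copy of $H$, follow the prefix of $Q'_0$, then a subpath of $K_{1,r}$, the link of $Q'_1$, a subpath of $K_{2,r}$, and so on, until a subpath of $K_{g,r}$ brings us to the first vertex of the suffix of $Q'_0$. This part of the walk goes from $s\in L_0$ to $L_h$. Then pass to the copy of $G$ and follow that suffix to $t$.

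Each $Q'_w$ contains a given vertex with probability at most $\varepsilon/\beta$, and the paths $K_{w,r}$ are disjoint. So each vertex of $G^*$ lies on the walk with probability at most
\[
\frac1m+\frac{g\varepsilon}{\beta}=\frac2m.
\]

Suppose that we have chosen $i<N$ pairs of $\cD$ with the following two properties. Their sources are distinct vertices of $L_0$ and are linked to $L_h$ in $H$. Their sinks are distinct, and their copies in the copy of $G$ are the ends of a linkage from $L_0$ in $G^*$. By Corollary~\ref{cor:closure}, there are $i$ vertices such that the random source $s$ can be added whenever the walk avoids them. By the same corollary applied to the reverse of $G^*$, there are $i$ vertices such that $t$ can be added whenever the walk avoids them. The walk meets one of these $2i$ vertices with probability at most $4i/m<1$. Hence some further pair can be added.

We continue until we have $N$ pairs. Let $\cA$ be the resulting linkage in $H$. Each path of the linkage in $G^*$ splits into a path $A'_j$ of $H$ and a path $B_j$ of $G$, which we index by the sink $t_j$. These satisfy S3 and S4.
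\end{proof}

\section{Linking in a strip}\label{sec:link}

Throughout this section $k\ge2$, and
\[
\gamma=5k^2,\qquad N_0=11k^3,\qquad N=(2\gamma+1)N_0,\qquad h=2\gamma N_0(5\gamma+8)+1.
\]

\begin{theorem}\label{thm:link}
An instance with a strip of width $N$ and length $h$ has a half-integral routing of $k$ pairs.
\end{theorem}

We outline the argument first. The paths of $\cA$ enter the layers in increasing order. We look for paths to the sinks which also leave a sequence of regions of the strip in a common order. If many paths can pass through one part of the strip and then reach the sinks without being forced back into it, we get the increasing order. Otherwise, Menger's theorem shows that most paths of $\cB$ must run backwards through many parts of the strip, and we get the decreasing order. Subsection~\ref{sec:gates} shows that either order is enough, and Subsection~\ref{sec:order} finds one of them.

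\subsection{Routing through ordered gates}\label{sec:gates}

\begin{lemma}\label{lem:gates}
For $1\le j\le N_0$, let $(s_j,t_j)\in\cD$. Let $\{A_j\}$ and $\{B_j\}$ be linkages such that $A_j$ starts at $s_j$ and $B_j$ ends at $t_j$. Let $C_1,\dots,C_\gamma$ be disjoint vertex sets, called \emph{gates}, and let $\prec$ be one of the two orders $<$ and $>$. Suppose that for all $j$ and $w$ there are vertices $a_{j,w}$ of $A_j$ and $b_{j,w}$ of $B_j$ satisfying the following.
\begin{itemize}
\item[\bf G1:] There is a path from $a_{j,w}$ to $b_{j,w}$ contained in $C_w$.
\item[\bf G2:] The segment of $A_j$ from $s_j$ to $a_{j,w}$ avoids $C_{w'}$ for all $w'>w$.
\item[\bf G3:] The segment of $B_j$ from $b_{j,w}$ to $t_j$ avoids $C_{w'}$ for all $w'\prec w$.
\end{itemize}
Then there is a half-integral routing of $k$ pairs.
\end{lemma}

\begin{proof}
The pairs are distinct, since the $A_j$ are disjoint. It suffices to find walks for $k$ of the pairs with each vertex on at most two of the walks.

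Divide the gates into $5k$ \emph{blocks} of $k$ consecutive gates. For a block $b$, let $C(b)$ be the union of its gates. Let $A_j^b$ be the longest of the $k$ segments in G2 corresponding to gates in $b$, and let $B_j^b$ be the longest of the $k$ segments in G3. Define a directed graph $\Gamma_b$ on $\{1,\dots,N_0\}$ which has an edge $(i,l)$, for $i\ne l$, whenever $A_i^b$ and $B_l^b$ have a common vertex in $C(b)$.

Suppose that some $\Gamma_b$ has an independent set $I$ of size $k$. Assign to each $j\in I$ its own gate $C_w$ in $b$. Route $(s_j,t_j)$ along $A_j$ to $a_{j,w}$, then inside $C_w$ to $b_{j,w}$, and then along $B_j$. The first parts of these walks are pairwise disjoint, as are the middle parts and the last parts. So a vertex on three of the walks would lie in $C(b)$, on $A_i^b$ and on $B_l^b$, for some distinct $i,l\in I$. This is impossible since $I$ is independent.

We may thus assume that no $\Gamma_b$ has an independent set of size $k$. Let $b_0$ be the first block in the order $\prec$.

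\begin{claim}
Every set $U$ of at least $8k^3$ indices contains distinct $i,j,l$ such that $A_j\cup B_l\cup A_i\cup B_j$ contains a walk from $s_j$ to $t_j$.
\end{claim}

By Tur\'an's theorem, each $\Gamma_b[U]$ has at least
\[
\frac{|U|}2\left(\frac{|U|}{k-1}-1\right)\ge\frac{|U|^2}{2k}
\]
edges. Fix $4k$ blocks other than $b_0$. By averaging, there is an index $i\in U$ whose out-neighbourhoods $U_b$ in the graphs $\Gamma_b[U]$ satisfy $\sum_b|U_b|\ge2|U|$, where the sum is over these blocks. An index lying in $t$ of the sets $U_b$ lies in at least $t-1$ of their pairwise intersections. Hence
\[
\sum_{b<b'}|U_b\cap U_{b'}|\ge|U|,
\]
and there are blocks $b<b'$, both different from $b_0$, with $|U_b\cap U_{b'}|\ge|U|/(8k^2)\ge k$. This intersection is not independent in $\Gamma_{b_0}$, so it contains an edge $(j,l)$ of $\Gamma_{b_0}$. We now have vertices
\[
v_1\in A_j\cap B_l\cap C(b_0),\qquad v_2\in A_i^b\cap B_l^b,\qquad v_3\in A_i\cap B_j\cap C(b').
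\]
By G3, $B_l^b$ is a final segment of $B_l$ which avoids $C(b_0)$. So $v_1$ precedes $v_2$ on $B_l$. By G2, $A_i^b$ is an initial segment of $A_i$ which avoids $C(b')$. So $v_2$ precedes $v_3$ on $A_i$. We can therefore follow $A_j$ to $v_1$, then $B_l$ to $v_2$, then $A_i$ to $v_3$, and finally $B_j$ to $t_j$. This proves the claim.

Since $N_0\ge8k^3+3k$, we can apply the claim $k$ times, each time discarding the three indices used. Each path of the two linkages is then used by at most one of the $k$ walks. Hence each vertex lies on at most two of them.
\end{proof}

\subsection{Finding ordered gates}\label{sec:order}

\begin{proof}[Proof of Theorem~\ref{thm:link}]
Put $\lambda=5\gamma$. Divide the layers $L_1,\dots,L_{h-1}$ into $2\gamma N_0$ consecutive \emph{sections} of $\lambda+8$ layers each. For a section $\sigma$, define $u=u(\sigma)$ so that the section is $L[u-6,u+\lambda+1]$, and let
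\[
U_\sigma=L[u,u+\lambda-1].
\]
Let $G_\sigma$ be obtained from $G$ by deleting every edge whose tail is in $U_\sigma$, except for the edges of $H$ whose head is not in $L_{u-1}$. By S1, we have the following.
\begin{itemize}
\item[($*$)] A path of $G_\sigma$ from a layer $L_i\subseteq U_\sigma$ to a vertex outside $U_\sigma$ meets each of $L_i,\dots,L_{u+\lambda-1}$.
\end{itemize}
Let $T_\sigma=\{t_1,\dots,t_N\}\setminus U_\sigma$.

\medskip
{\bf Case 1:} For some section $\sigma$, there is a linkage of $N_0$ paths from $L_u$ to $T_\sigma$ in $G_\sigma$.

Keep only the $N_0$ pairs whose sinks are reached, and let $\hat B_j$ be the path of this linkage ending at $t_j$. Divide $U_\sigma$ into $\gamma$ gates of five consecutive layers. For the gate $C_w=L[i-1,i+3]$, let $a_{j,w}$ be the first vertex of $A_j$ in $L_i$, and let $b_{j,w}$ be the last vertex of $\hat B_j$ in $L_{i+2}$. These vertices exist by S1, S3 and ($*$).

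Now G1 follows from S2, and G2 follows from S1. By ($*$), if $\hat B_j$ met an earlier gate after $b_{j,w}$, it would have to meet $L_{i+2}$ again. So G3 holds with $\prec$ equal to $<$, and Lemma~\ref{lem:gates} gives the routing.

\medskip
{\bf Case 2:} No section has such a linkage.

By Menger's theorem, for each section $\sigma$ there is a set $Z_\sigma$ of fewer than $N_0$ vertices meeting all paths of $G_\sigma$ from $L_{u(\sigma)}$ to $T_\sigma$. Call a vertex \emph{$\sigma$-reachable} if it can be reached from $L_{u(\sigma)}$ in $G_\sigma-Z_\sigma$. A path of $G$ avoiding $U_\sigma$ is a path of $G_\sigma$, and so we have the following.
\begin{itemize}
\item[($**$)] Every path of $G-Z_\sigma$ from a $\sigma$-reachable vertex to one of $t_1,\dots,t_N$ meets $U_\sigma$.
\end{itemize}

Form a graph on the sections by joining distinct $\sigma$ and $\sigma'$ whenever $Z_\sigma$ meets $\sigma'$ or $Z_{\sigma'}$ meets $\sigma$. Every subgraph of this graph has average degree at most $2N_0-2$, so it is $(2N_0-1)$-colourable. Hence there are $\gamma$ pairwise nonadjacent sections $\sigma_1,\dots,\sigma_\gamma$, which we list in increasing order. Put
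\[
u_w=u(\sigma_w),\qquad C_w=L[u_w-3,u_w+\lambda],\qquad Z=Z_{\sigma_1}\cup\dots\cup Z_{\sigma_\gamma}.
\]
There are at most $2|Z|\le2\gamma N_0$ indices $j$ for which $A'_j$ or $B_j$ meets $Z$. Keep $N_0$ of the other indices, and fix one of them, say $j$.

The segment of $A'_j$ from its last vertex in $L_{u_w}$ stays in the layers from $L_{u_w}$ onwards. It is therefore a path of $G_{\sigma_w}-Z$, and all its vertices are $\sigma_w$-reachable. This has two consequences.

First, the initial vertex of $B_j$ is $\sigma_w$-reachable. So $B_j$ meets $U_{\sigma_w}$ by ($**$).

Second, every vertex $x$ of $C_{w'}$ with $w'>w$ is $\sigma_w$-reachable. Indeed, the segment of $A'_j$ meets $L_{u_{w'}-5}$, and by S2 there is a path from there to $x$ inside the section $\sigma_{w'}$. That section is disjoint from both $U_{\sigma_w}$ and $Z_{\sigma_w}$.

Let $a_{j,w}$ be the first vertex of $A_j$ in $L_{u_w-2}$, and let $b_{j,w}$ be the last vertex of $B_j$ in $U_{\sigma_w}$. Again G1 follows from S2, and G2 follows from S1. If $B_j$ met a gate $C_{w'}$ with $w'>w$ after $b_{j,w}$, then by ($**$) it would meet $U_{\sigma_w}$ again. So G3 holds with $\prec$ equal to $>$, and Lemma~\ref{lem:gates} completes the proof.
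\end{proof}

\section{Proofs of Theorems \ref{thm:round} and \ref{thm:EP} and Corollary \ref{cor:approx}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
The case $k=1$ is trivial. For $k\ge2$, take $N$ and $h$ as in Section~\ref{sec:link}. Then $N=O(k^5)$ and $h=O(k^7)$, so
\[
C_0k^{12}(Nh)^{15}=O(k^{192}).
\]
By Theorem~\ref{thm:strip}, we obtain either the routing or a strip in the instance or its reverse. In the latter case Theorem~\ref{thm:link} gives the routing.

We now check the running time. A fractional routing has value at most $|V(G)|$, so all our parameters are polynomially bounded. The linear program in Lemma~\ref{lem:geo} can be solved in polynomial time, with an optimal dual solution and with $\mu$ of polynomial support, because separation for its dual is a shortest path problem.

All probabilities in Lemma~\ref{lem:hub} can then be computed exactly. The sampling step is derandomized by conditional expectations, and $P$ and $Q_0$ are found by inspecting the support. The pairs of the strip are chosen one at a time by maximum flow computations, which also give the linkages and the sets $Z_\sigma$.

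In Lemma~\ref{lem:gates} we do not need to decide whether $\Gamma_b$ has an independent set of size $k$. If $\Gamma_b[U]$ has too few edges, then the greedy algorithm finds such a set. Otherwise we test any $k$ elements of $U_b\cap U_{b'}$, which either are independent in $\Gamma_{b_0}$ or contain the edge that we need.
\end{proof}

For Theorem~\ref{thm:EP} we use the following result, which improves the cubic bound of \cite{CKR}.

\begin{theorem}[Gupta \cite{Gupta}]\label{thm:gupta}
In a directed network with terminal pairs and all edge capacities at least one, the minimum capacity of a set of edges separating every pair is $O(F^2)$, where $F$ is the maximum value of a multicommodity flow.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:EP}]
If there is no half-integral routing of $k$ pairs, then $F<Ck^{192}$ by Theorem~\ref{thm:round}. Replace each vertex $v$ by an edge $(v^-,v^+)$, each edge $(u,v)$ by $(u^+,v^-)$, and each pair $(s,t)$ by $(s^-,t^+)$. Give every edge capacity one. The maximum multicommodity flow in this network has value $F$. By Theorem~\ref{thm:gupta}, some set of $O(F^2)$ edges separates all the pairs. Replacing each edge $(v^-,v^+)$ or $(u^+,v^-)$ of this set by the vertex $v$ gives a multicut of size $O(k^{384})$.
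\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:approx}]
Let $\mathrm{OPT}\ge1$ be the optimum. Giving weight $\frac12$ to each path of an optimal routing shows that $F\ge\mathrm{OPT}/2$. We compute $F$ and apply Theorem~\ref{thm:round} with the largest admissible $k$, or output a single demand path if there is no such $k$. This routes $\Omega(\mathrm{OPT}^{1/192})$ pairs, and the ratio follows since $\mathrm{OPT}\le|\cD|$.

For edge congestion, give each pair $(s,t)$ a new edge entering $s$ and a new edge leaving $t$, each with a new vertex as its other end. Pass to the line digraph, and use these two edges as the terminals of the pair. A path for a pair in the original graph gives a demand path in the line digraph. Conversely, a demand path in the line digraph gives a walk which contains such a path. Vertex congestion in the line digraph corresponds to edge congestion in the original graph, so the result for vertices applies.
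\end{proof}

\section{Lower bounds}\label{sec:lower}

We recall two known constructions which show how far our results could be improved.

The congestion in Theorems~\ref{thm:round} and~\ref{thm:EP} cannot be reduced to one, by a directed version of the example of Garg, Vazirani and Yannakakis \cite{GVY}. Place $s_1,\dots,s_n,t_1,\dots,t_n$ in this order on a circle, so that no three of the chords $s_it_i$ are concurrent. Put a vertex at each crossing, direct each chord from $s_i$ to $t_i$, and let $\cD$ consist of the pairs $(s_i,t_i)$. Giving weight $\frac12$ to each chord yields a fractional routing of value $n/2$, so every multicut has at least $n/2$ vertices. By planarity, any two demand paths share a vertex.

The exponent in Theorem~\ref{thm:round} cannot be reduced to $1+o(1)$. Chuzhoy, Guruswami, Khanna and Talwar \cite{CGKT} constructed directed graphs on $n$ vertices in which the fractional optimum exceeds the best routing with edge congestion two by a factor $n^{\Omega(1)}$. The fractional optimum $F$ is at most polynomial in $n$. So the reduction in the proof of Corollary~\ref{cor:approx} gives instances with $F$ arbitrarily large in which every half-integral routing has at most $F^{1-\Omega(1)}$ pairs.

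\begin{thebibliography}{99}

\bibitem{CLNS} V. A. Campos, R. Lopes, R. Nogueira and I. Sau. Polynomial directed treewidth forces a large bramble with congestion two. arXiv:2610.13270, 2026.

\bibitem{CC} C. Chekuri and J. Chuzhoy. Polynomial bounds for the grid-minor theorem. \emph{J. ACM} 63, 2016.

\bibitem{CEP} C. Chekuri, A. Ene and M. Pilipczuk. Constant congestion routing of symmetric demands in planar directed graphs. \emph{SIAM J. Discrete Math.} 32, 2018.

\bibitem{CKR} J. Cheriyan, H. Karloff and Y. Rabani. Approximating directed multicuts. \emph{Combinatorica} 25, 2005.

\bibitem{CGKT} J. Chuzhoy, V. Guruswami, S. Khanna and K. Talwar. Hardness of routing with congestion in directed graphs. In \emph{STOC}, 2007.

\bibitem{CL} J. Chuzhoy and S. Li. A polylogarithmic approximation algorithm for edge-disjoint paths with congestion 2. \emph{J. ACM} 63, 2016.

\bibitem{CW} L. J. Cowen and C. G. Wagner. Compact roundtrip routing in directed networks. \emph{J. Algorithms} 50, 2004.

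\bibitem{EMW} K. Edwards, I. Muzi and P. Wollan. Half-integral linkages in highly connected directed graphs. In \emph{ESA}, 2017. arXiv:1611.01004.

\bibitem{GVY} N. Garg, V. V. Vazirani and M. Yannakakis. Primal-dual approximation algorithms for integral flow and multicut in trees. \emph{Algorithmica} 18, 1997.

\bibitem{GKKK} A. C. Giannopoulou, K. Kawarabayashi, S. Kreutzer and O. Kwon. Directed tangle tree-decompositions and applications. In \emph{SODA}, 2022.

\bibitem{Gupta} A. Gupta. Improved results for directed multicut. In \emph{SODA}, 2003.

\bibitem{GKRSY} V. Guruswami, S. Khanna, R. Rajaraman, B. Shepherd and M. Yannakakis. Near-optimal hardness results and approximation algorithms for edge-disjoint paths and related problems. \emph{J. Comput. System Sci.} 67, 2003.

\bibitem{HKMM} M. Hatzel, S. Kreutzer, M. G. Milani and I. Muzi. Cycles of well-linked sets and an elementary bound for the directed grid theorem. In \emph{FOCS}, 2024.

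\bibitem{KKKK} K. Kawarabayashi, D. Kr\'al', M. Kr\v{c}\'al and S. Kreutzer. Packing directed cycles through a specified vertex set. In \emph{SODA}, 2013.

\bibitem{Perfect} H. Perfect. Applications of Menger's graph theorem. \emph{J. Math. Anal. Appl.} 22, 1968.

\bibitem{RT} P. Raghavan and C. D. Thompson. Randomized rounding: a technique for provably good algorithms and algorithmic proofs. \emph{Combinatorica} 7, 1987.

\bibitem{Srinivasan} A. Srinivasan. Improved approximations for edge-disjoint paths, unsplittable flow, and related routing problems. In \emph{FOCS}, 1997.

\end{thebibliography}

\end{document}
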